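\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{thm}{Theorem}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\head}[1]{\medskip\noindent\textit{\textbf{#1}}.}

\begin{document}

\title{\bf Phase Locking: Null Sums of Incommensurable Cantor Sets Above the Critical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C_a$ and $C_b$ be central Cantor sets with $\log a/\log b$ irrational and dimensions adding up to more than one. Then $C_a+\lambda C_b$ has dimension one for every $\lambda\neq0$, and positive length for almost every $\lambda$. Nazarov, Peres and Shmerkin suggested that the length may vanish for some $\lambda\ne0$ when $1/a$ and $1/b$ are Pisot numbers, and left this open.

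We prove that such null sums exist. The sum has zero length for a dense $G_\delta$ set of $\lambda$ whenever $1/a$ and $1/b$ are integers, in particular for $C_{1/3}+\lambda C_{1/4}$, and also for infinitely many pairs of irrational Pisot numbers. For any number of Cantor sets with integer bases $m_i$ and digits $\{0,\dots,r_i\}$, we find the exact threshold: every sum of nonzero dilates has positive length if and only if $\sum_i r_i/(m_i-1)\ge1$. In this class, therefore, neither incommensurability nor dimensions close to one allow any weakening of Newhouse's thickness condition.
\end{abstract}

\section{Introduction}

\head{Background} Arithmetic sums of Cantor sets arise in homoclinic bifurcations, in Diophantine approximation and in spectral theory. The basic examples are the central Cantor sets
\[
C_a=\Big\{(1-a)\sum_{n\ge0}d_na^n:\ d_n\in\{0,1\}\Big\},\qquad 0<a<\tfrac12,
\]
of Hausdorff dimension $\log2/\log(1/a)$. We call two ratios, or their reciprocals, \emph{incommensurable} if the quotient of their logarithms is irrational. In that case Peres and Shmerkin \cite{PS} proved that
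\begin{equation}\label{eq:PS}
\dim(C_a+\lambda C_b)=\min\{1,\dim C_a+\dim C_b\}\qquad\text{for every }\lambda\ne0 .
\end{equation}
Thus the dimension part of Marstrand's projection theorem has no exceptional $\lambda$.

The other part of Marstrand's theorem gives positive length for almost every $\lambda$ when $\dim C_a+\dim C_b>1$. Does that part have exceptions? Nazarov, Peres and Shmerkin \cite[Theorem 4.1]{NPS} showed that the convolution of the natural measures is singular for a dense $G_\delta$ set of $\lambda$ if $1/a$ and $1/b$ are incommensurable Pisot numbers. In their closing remarks they suggested that the set $C_a+\lambda C_b$ may itself be Lebesgue null for some $\lambda\neq 0$, and noted that they had no proof.

\head{Challenges} Three obstacles stand in the way of such an example.
\begin{enumerate}
\item \textbf{No loss of dimension}. By \eqref{eq:PS}, no covering argument can save a power of the scale.
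\item \textbf{Few candidates}. The set of $\lambda$ with a null sum has Hausdorff dimension zero \cite{SS}, so averaging over $\lambda$ will not find one.
\item \textbf{Measures do not control supports}. A singular measure can have an interval as its support. For $1/a=1+\sqrt2$ and $1/b=3$ the singularity theorem applies, and yet every sum contains an interval (Lemma \ref{lem:thick}). A proof must therefore account for all digit sequences, including the atypical ones.
\end{enumerate}

\head{Contributions} We show that null sums exist, and we determine when they do in a natural class.
\begin{enumerate}
\item We give an arithmetic condition on the dilations under which a linear image of a product of self-similar sets is null (Theorem \ref{thm:lock}). For two incommensurable summands, one null sum forces a dense $G_\delta$ set of them (Theorem \ref{thm:zeroone}).
\item We confirm the suggestion of \cite{NPS} for all incommensurable pairs of integers and for infinitely many pairs of irrational Pisot numbers (Corollary \ref{cor:NPS}).
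\item For integer bases and consecutive digits, we obtain a necessary and sufficient condition for all sums of dilates to have positive length (Theorem \ref{thm:sharp}).
\item For every incommensurable Pisot pair, we obtain null sums after passing to self-similar subsets of almost the same dimension (Theorem \ref{thm:all}).
\end{enumerate}
The proofs are elementary. We do not classify all Pisot pairs, and Section \ref{sec:disc} specifies the ones that remain undecided.

\head{Outline} Section \ref{sec:lit} reviews earlier work. Section \ref{sec:phase} states the criterion and applies it to central Cantor sets. Section \ref{sec:sharp} contains the exact threshold and two extensions. Section \ref{sec:ex} lists examples, and Section \ref{sec:disc} describes what is left open. All proofs are in the appendices.

\section{Related Literature}\label{sec:lit}
Three lines of work bear directly on our results.

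\head{Large sums} Solomyak \cite{So} proved that $C_a+C_b$ has positive length for almost all $(a,b)$ with dimension sum above one. Shmerkin \cite{Sh} and Shmerkin and Solomyak \cite{SS} reduced the exceptional sets of ratios and of dilations to Hausdorff dimension zero. Moreira and Yoccoz \cite{MY} obtained stable intersections for generic nonlinear pairs, and Takahashi \cite{Ta} created intervals in sums of self-similar sets by small perturbations. Newhouse's gap lemma \cite{Ne}, extended to several summands by Astels \cite{As}, needs no genericity but assumes large thickness. We show that the exceptional set of dilations can be nonempty in the incommensurable case.

\head{Small projections} The use of Pisot numbers to produce singular measures goes back to Erd\H{o}s \cite{Er}. The idea of choosing $\lambda$ so that powers of two Pisot numbers nearly coincide infinitely often is due to Nazarov, Peres and Shmerkin \cite{NPS}, and our locked dilations are a version of theirs. Rapaport \cite{Ra} gave a related construction for planar self-similar measures with dense rotations; see also the survey \cite[Section 5.1]{Fa}. Those arguments bound Fourier coefficients from below. We instead confine all the phases to a proper closed subset of the circle, which gives information about the support.

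\head{Sums of distinct powers} Burr, Erd\H{o}s, Graham and Li \cite{BEGL} studied integers that are sums of distinct powers of $m_1,\dots,m_k$. They record Pomerance's observation that not all large integers are such sums when $\sum_i1/(m_i-1)<1$, because nearly equal powers create gaps. Hasler and Melfi \cite{HM} used these gaps for the bases $3$ and $4$, and the discussion of Erd\H{o}s Problem 125 in \cite{Bl} iterates the resulting loss to show that the lower density is zero. The inequality behind our integer examples is the same one. We combine it with the choice of dilations from \cite{NPS} and with the Lebesgue density theorem.

\section{Phase Sets and Their Applications to Sums}\label{sec:phase}
We first define the sets and two numerical indicators. We then state the general criterion and specialize it to two summands.

\subsection{Sets, Phases, and Indicators}

\head{Sets} For a base $\beta>1$ and a finite digit set $D\subset\R$, put
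\[
K(\beta,D)=\Big\{\sum_{n\ge1}d_n\beta^{-n}:d_n\in D\Big\},\qquad K_r(\beta)=K(\beta,\{0,1,\dots,r\}),
\]
where $r\ge1$ is an integer. The base is regarded as part of the data of the set. For $\beta>2$ we have $C_{1/\beta}=(\beta-1)K_1(\beta)$. A \emph{Pisot number} is a real algebraic integer greater than one whose other conjugates lie in the open unit disc. This includes the integers $m\ge2$. We write $\T=\R/\Z$, and $\|x\|$ for the distance from $x$ to $\Z$.

\head{Phases} For $K=K(\beta,D)$ and $\xi\ne0$, the \emph{phase set} is
\[
\Phi(K,\xi)=\overline{\{\xi\beta^mx \bmod 1:\ x\in K,\ m=0,1,2,\dots\}}\subset\T .
\]

\head{Indicators} The \emph{width} $W(K)$ is the infimum, over $\xi\neq0$, of the length of the shortest closed arc containing $\Phi(K,\xi)$. Here $\T$ counts as an arc of length one. The \emph{normalized thickness} of $K_r(\beta)$ is
\[
T(K_r(\beta))=\frac r{\beta-1}.
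\]
When $T<1$, the Newhouse thickness is $\tau=T/(1-T)$. Hence $T_1+T_2\ge1$ is the usual condition $\tau_1\tau_2\ge1$.

The width can be estimated as follows. We write $\|f\|_A$ for the sum of the absolute values of the Fourier coefficients of a function $f$ on the unit circle.

\begin{lemma}\label{lem:width}
For every $\xi\ne0$ we have $W(K_r(\beta))\le r\sum_{n\in\Z}\|\xi\beta^n\|$. If $\beta$ is a Pisot number with minimal polynomial $P$, then $W(K_r(\beta))\le r\|1/P\|_A$.
\end{lemma}

The second bound uses the fundamental homoclinic point of $P$, a standard object in algebraic dynamics \cite{LS}. We need three special cases, which are verified in Appendix \ref{app:ind}.

\medskip\noindent\textbf{Example I: Integers}. For an integer $m\ge2$,
\[
W(K_r(m))\le \frac r{m-1}=T(K_r(m)).
\]

\noindent\textbf{Example II: Quadratic units}. If $\beta>1$ is a quadratic unit whose minimal polynomial has discriminant $\Delta$, then
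\[
W(K_1(\beta))\le\frac{\beta+1}{(\beta-1)\sqrt\Delta}.
\]

\noindent\textbf{Example III: Arbitrary degree}. For $n\ge1$, the polynomial $z^{n+1}-5z^n-1$ is the minimal polynomial of a Pisot number $\gamma_n\in(5,5.2)$, and $W(K_1(\gamma_n))\le1/3$.

\subsection{Locked Dilations}
Fix sets $K^{(i)}=K(\beta_i,D_i)$ and numbers $\xi_i\ne0$ for $1\le i\le k$. We say that $t\in(\R\setminus\{0\})^k$ is \emph{locked} if there are real numbers $\omega_j\to\infty$ and integers $m_{ij}\ge0$ such that
\begin{equation}\label{eq:lock}
\sup_{i,j}\big|\omega_jt_i-\xi_i\beta_i^{m_{ij}}\big|<\infty .
\end{equation}
Let $L$ be a nonzero $d\times k$ integer matrix. It defines both a linear map $\R^k\to\R^d$ and a homomorphism $\T^k\to\T^d$.

\begin{assumption}[Missing phase]\label{ass:gap}
$L\big(\Phi(K^{(1)},\xi_1)\times\dots\times\Phi(K^{(k)},\xi_k)\big)\ne\T^d$.
\end{assumption}

\begin{thm}\label{thm:lock}
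\textup{(i)} There is a locked vector $t$ with $t_i/\xi_i>0$ for all $i$.

\textup{(ii)} Under Assumption \ref{ass:gap}, the set $L(t_1K^{(1)}\times\dots\times t_kK^{(k)})$ has zero $d$-dimensional Lebesgue measure for every locked $t$.
\end{thm}

Two comments are in order. First, sums correspond to $L=(1,\dots,1)$. If $\sum_iW(K^{(i)})<1$, we can choose the $\xi_i$ so that the phase sets lie in arcs of total length less than one, and Assumption \ref{ass:gap} then holds. The signs of the $\xi_i$ can be prescribed, since $\Phi(K,-\xi)=-\Phi(K,\xi)$. Second, the errors in \eqref{eq:lock} need only be bounded. They may be much larger than the missing arc.

\subsection{Two Summands}
For two sets with incommensurable bases, only two behaviors are possible.

\begin{thm}\label{thm:zeroone}
Let $K=K(\beta,D)$ and $K'=K(\gamma,D')$, with $\beta$ and $\gamma$ incommensurable. Let $I$ be $(0,\infty)$ or $(-\infty,0)$. Then the function $\lambda\mapsto\Leb(K+\lambda K')$ is either bounded away from zero on every compact subset of $I$, or zero on a dense $G_\delta$ subset of $I$. If $W(K)+W(K')<1$, the second alternative holds on both half-lines.
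\end{thm}

Together with Examples I--III, this gives the null sums sought in \cite{NPS}.

\begin{cor}\label{cor:NPS}
In each of the following cases, $a$ and $b$ are incommensurable, and $C_a+\lambda C_b$ has zero Lebesgue measure for a dense $G_\delta$ set of $\lambda\in\R\setminus\{0\}$:
\begin{enumerate}
\item[\textup{(i)}] $1/a$ and $1/b$ are any incommensurable integers greater than two;
\item[\textup{(ii)}] $1/a=(3+\sqrt{13})/2$ and $1/b=\gamma_n$, for any $n\ge1$.
\end{enumerate}
The dimension sum exceeds one for the integer pairs $(3,4)$, $(3,5)$ and $(3,6)$, and for all pairs in \textup{(ii)}. Moreover, $C_{1/3}+\lambda C_{1/4}$ is null whenever $\lambda>0$ and, for some $R$, the inequality
\begin{equation}\label{eq:pillai}
|3^j\lambda-2\cdot4^l|\le R
\end{equation}
has infinitely many solutions in nonnegative integers $j,l$.
\end{cor}

By \eqref{eq:PS}, each of these sums with dimension sum above one is a compact set of Hausdorff dimension one and length zero.

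\section{Sharp Thresholds}\label{sec:sharp}
Small width produces a null sum, while large thickness produces intervals. For integer bases the two conditions are complementary.

\subsection{Integer Bases}
The positive direction is the following case of the gap lemma \cite{Ne,As}. We include a short proof based on Kakeya's criterion for subsums \cite{Ka}.

\begin{lemma}\label{lem:thick}
If $\beta_1,\dots,\beta_k>1$ and $\sum_ir_i/(\beta_i-1)\ge1$, then $\sum_it_iK_{r_i}(\beta_i)$ contains an interval for every $t\in(\R\setminus\{0\})^k$.
\end{lemma}

\begin{thm}\label{thm:sharp}
Let $m_i\ge2$ and $1\le r_i\le m_i-1$ be integers, for $1\le i\le k$. The following are equivalent.
\begin{enumerate}
\item \textbf{Thickness}: $\sum_ir_i/(m_i-1)\ge1$.
\item \textbf{Interior}: $\sum_it_iK_{r_i}(m_i)$ contains an interval for every $t\in(\R\setminus\{0\})^k$.
\item \textbf{Length}: $\sum_it_iK_{r_i}(m_i)$ has positive Lebesgue measure for every $t\in(\R\setminus\{0\})^k$.
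\end{enumerate}
\end{thm}

The threshold does not involve the dimensions, nor any multiplicative relation among the bases. It has the following consequence for intersections.

\begin{cor}\label{cor:stable}
Let $\tau,\tau'>0$ satisfy $\tau\tau'<1$, and let $\varepsilon>0$. There are self-similar Cantor sets $K,K'$ with incommensurable ratios, thicknesses at least $\tau,\tau'$, and dimensions greater than $1-\varepsilon$, such that
\[
\{(\lambda,u)\in\R^2:\ K\cap(\lambda K'+u)\ne\emptyset\}
\]
is nowhere dense. The latter conclusion also holds for every pair in Corollary \ref{cor:NPS}.
\end{cor}

In particular, no affine copies of $C_{1/3}$ and $C_{1/4}$ intersect stably. An arbitrarily small dilation and translation of one of them makes them disjoint.

\subsection{Extensions}

\head{All Pisot pairs} By Lemma \ref{lem:thick}, the suggestion of \cite{NPS} cannot hold for every Pisot pair. It does hold after an arbitrarily small loss of dimension.

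\begin{thm}\label{thm:all}
Let $1/a,1/b>2$ be incommensurable Pisot numbers, and let $\varepsilon>0$. There are self-similar sets $E\subset C_a$ and $F\subset C_b$ with incommensurable ratios, $\dim E>\dim C_a-\varepsilon$ and $\dim F>\dim C_b-\varepsilon$, such that $E+\lambda F$ is null for a dense $G_\delta$ set of $\lambda$.
\end{thm}

\head{Triple intersections} The digit restrictions defining $K_1(3)$, $K_2(5)$ and $K_3(7)$ are those in the question of whether $\binom{2n}n$ is coprime to $105$ infinitely often \cite{EGRS}. The three dimensions add up to $2.02\ldots$, so a dimension count suggests that suitable translates of the three sets should meet with positive probability. Moreover, any two of the sets satisfy the thickness condition. Nevertheless, the prediction fails for some dilations.

\begin{cor}\label{cor:triple}
There are $t_1,t_2,t_3>0$ such that
\[
(t_1K_1(3)+u_1)\cap(t_2K_2(5)+u_2)\cap t_3K_3(7)=\emptyset
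\]
for all $(u_1,u_2)$ outside a compact set of zero area.
\end{cor}

\section{Examples}\label{sec:ex}
Table \ref{tab} lists incommensurable Pisot pairs with dimension sum above one and width sum below one. Theorem \ref{thm:zeroone} applies to each row. The width bounds come from Examples I and II and are rounded upward.

\begin{table}[ht]
\centering
\begin{tabular}{cccc}
\toprule
$1/a$ & $1/b$ & $\dim C_a+\dim C_b$ & Bound on the width sum\\
\midrule
$3$ & $4$ & $1.131$ & $5/6$\\
$3$ & $5$ & $1.062$ & $3/4$\\
$3$ & $6$ & $1.018$ & $7/10$\\
$3$ & $2+\sqrt5$ & $1.111$ & $0.862$\\
$1+\sqrt2$ & $8$ & $1.120$ & $0.997$\\
$(3+\sqrt{13})/2$ & $2+\sqrt5$ & $1.060$ & $0.881$\\
$2+\sqrt3$ & $2+\sqrt5$ & $1.006$ & $0.862$\\
\bottomrule
\end{tabular}
\caption{\small Pairs for which $C_a+\lambda C_b$ has dimension one for all $\lambda\ne0$ and length zero for a dense $G_\delta$ set of $\lambda$.}\label{tab}
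\end{table}

\section{Discussion}\label{sec:disc}
Incommensurability removes all exceptions from the dimension part of Marstrand's theorem for $C_a+\lambda C_b$, but it does not remove them from the part about length. For the pairs in Table \ref{tab}, the sum has positive length for almost every $\lambda$ and zero length for a topologically generic $\lambda$. Two questions remain.

\subsection{The Remaining Pisot Pairs}
For irrational Pisot bases, our bounds on the width exceed the normalized thickness. Theorem \ref{thm:zeroone} and Lemma \ref{lem:thick} do not decide the pairs with $T_1+T_2<1\le W_1+W_2$. It would be interesting to know whether Assumption \ref{ass:gap}, for some choice of the $\xi_i$, is also necessary for a null sum when the dimension sum exceeds one. The same question arises for integer bases with arbitrary digit sets.

\subsection{Individual Dilations}
Condition \eqref{eq:pillai} is sufficient for a null sum, and Appendix \ref{app:lock} constructs solutions by a rapidly converging product. We do not know whether it is necessary. It fails for $\lambda=1$, so our results say nothing about $C_{1/3}+C_{1/4}$ itself. Likewise, Corollary \ref{cor:triple} does not decide the question about binomial coefficients.

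\begin{thebibliography}{99}\small
\bibitem{As} S. Astels. Cantor sets and numbers with restricted partial quotients. \emph{Trans. Amer. Math. Soc.} 352 (2000).
\bibitem{Bl} T. F. Bloom. Erd\H{o}s Problem 125 and its discussion. \texttt{erdosproblems.com/125}.
\bibitem{BEGL} S. A. Burr, P. Erd\H{o}s, R. L. Graham and W. W.-C. Li. Complete sequences of sets of integer powers. \emph{Acta Arith.} 77 (1996).
\bibitem{Er} P. Erd\H{o}s. On a family of symmetric Bernoulli convolutions. \emph{Amer. J. Math.} 61 (1939).
\bibitem{EGRS} P. Erd\H{o}s, R. L. Graham, I. Z. Ruzsa and E. G. Straus. On the prime factors of $\binom{2n}{n}$. \emph{Math. Comp.} 29 (1975).
\bibitem{Fa} K. J. Falconer. Seventy years of fractal projections. arXiv:2602.22002.
\bibitem{HM} M. F. Hasler and G. Melfi. On sums of distinct powers of 3 and 4. \emph{Combinatorics and Number Theory} 13 (2024).
\bibitem{Ka} S. Kakeya. On the partial sums of an infinite series. \emph{T\^ohoku Sci. Rep.} 3 (1914).
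\bibitem{LS} D. Lind and K. Schmidt. Homoclinic points of algebraic $\Z^d$-actions. \emph{J. Amer. Math. Soc.} 12 (1999).
\bibitem{MY} C. G. Moreira and J.-C. Yoccoz. Stable intersections of regular Cantor sets with large Hausdorff dimensions. \emph{Ann. of Math.} 154 (2001).
\bibitem{NPS} F. Nazarov, Y. Peres and P. Shmerkin. Convolutions of Cantor measures without resonance. \emph{Israel J. Math.} 187 (2012). arXiv:0905.3850.
\bibitem{Ne} S. Newhouse. The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms. \emph{Publ. Math. IH\'ES} 50 (1979).
\bibitem{PS} Y. Peres and P. Shmerkin. Resonance between Cantor sets. \emph{Ergodic Theory Dynam. Systems} 29 (2009). arXiv:0705.2628.
\bibitem{Ra} A. Rapaport. A self-similar measure with dense rotations, singular projections and discrete slices. \emph{Adv. Math.} 321 (2017). arXiv:1703.09977.
\bibitem{Sh} P. Shmerkin. On the exceptional set for absolute continuity of Bernoulli convolutions. \emph{Geom. Funct. Anal.} 24 (2014). arXiv:1303.3992.
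\bibitem{SS} P. Shmerkin and B. Solomyak. Absolute continuity of self-similar measures, their projections and convolutions. \emph{Trans. Amer. Math. Soc.} 368 (2016).
\bibitem{So} B. Solomyak. On the measure of arithmetic sums of Cantor sets. \emph{Indag. Math.} 8 (1997).
\bibitem{Ta} Y. Takahashi. Sums of two self-similar Cantor sets. arXiv:1808.05758.
\end{thebibliography}

\appendix
\bigskip\noindent Appendix \ref{app:lock} proves the two general theorems. Appendix \ref{app:ind} treats the two indicators, and Appendix \ref{app:cons} derives the remaining results.

\section{Proofs of Theorems \ref{thm:lock} and \ref{thm:zeroone}}\label{app:lock}

\subsection{Proof of Theorem \ref{thm:lock}(i)}
Apply Dirichlet's simultaneous approximation theorem to the numbers $\log\beta_1/\log\beta_i$. For every $\epsilon>0$ it gives positive integers $a_1,\dots,a_k$ with
\begin{equation}\label{eq:dir}
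|a_i\log\beta_i-a_1\log\beta_1|\le\epsilon\qquad(1\le i\le k).
\end{equation}
Start with $m_{i0}=0$ and $\omega_0=1$. For $j\ge1$, choose a solution of \eqref{eq:dir} with $\epsilon=2^{-j}/\omega_{j-1}$, and put
\[
m_{ij}=m_{i,j-1}+a_i,\qquad \omega_j=\beta_1^{m_{1j}},\qquad \rho_{ij}=\beta_i^{m_{ij}}/\omega_j .
\]
Then $\omega_j$ increases to infinity. With $\rho_{i0}=1$, we have
\[
|\log\rho_{ij}-\log\rho_{i,j-1}|\le2^{-j}/\omega_{j-1}.
\]
Hence $|\log\rho_{ij}|\le1$ for all $j$, and $\rho_{ij}$ converges to some $\rho_i>0$ with $|\log\rho_i-\log\rho_{ij}|\le2^{-j}/\omega_j$. The exponential function is $e$-Lipschitz on $[-1,1]$, so
\[
\big|\omega_j\rho_i-\beta_i^{m_{ij}}\big|=\omega_j|\rho_i-\rho_{ij}|\le e\,2^{-j}.
\]
Thus $t_i=\xi_i\rho_i$ defines a locked vector. \qed

\subsection{Proof of Theorem \ref{thm:lock}(ii)}
We use the maximum norm on $\R^k$ and $\R^d$ and the induced metric on $\T^d$. Let $|L|$ be the corresponding operator norm. The set
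\[
\Psi=L\big(\Phi(K^{(1)},\xi_1)\times\dots\times\Phi(K^{(k)},\xi_k)\big)
\]
is compact. By Assumption \ref{ass:gap}, it misses an open ball $B(z,2\eta)\subset\T^d$ with $0<\eta<1/4$. Put $\delta_{ij}=\omega_jt_i-\xi_i\beta_i^{m_{ij}}$, and choose $R\ge1$ with $|\delta_{ij}|\le R$ for all $i,j$.

Write $K^{(1)}\times\dots\times K^{(k)}$ as a finite union of nonempty compact sets of diameter at most $\eta/(R|L|)$. This decomposition does not depend on $j$. It suffices to show that, for each such set $E$, the compact set
\[
S=\{L(t_1x_1,\dots,t_kx_k):x\in E\}
\]
is null. Fix $x^0\in E$. For $x\in E$,
\[
\omega_jL(t_ix_i)_i=L\big(\xi_i\beta_i^{m_{ij}}x_i\big)_i+L\big(\delta_{ij}x_i^0\big)_i+L\big(\delta_{ij}(x_i-x_i^0)\big)_i .
\]
Since $L$ has integer entries, the first term lies in $\Psi$ modulo $\Z^d$. The second term is a vector $c_j$ that does not depend on $x$. The third has norm at most $\eta$. Therefore $\omega_jS$, reduced modulo $\Z^d$, misses $B(z+c_j,\eta)$.

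Let $Q$ be any axis-parallel cube of side $1/\omega_j$. Up to its boundary, $\omega_jQ$ is a fundamental domain for $\Z^d$. It follows that
\[
\Leb(S\cap Q)\le\big(1-(2\eta)^d\big)\Leb(Q).
\]
As $\omega_j\to\infty$, the set $S$ has no point of density one. By the Lebesgue density theorem, it is null. \qed

\subsection{Proof of Theorem \ref{thm:zeroone}}
Put $f(\lambda)=\Leb(K+\lambda K')$. For each $\epsilon>0$ and all $\lambda'$ close enough to $\lambda$, the set $K+\lambda'K'$ lies in the $\epsilon$-neighborhood of the compact set $K+\lambda K'$. Hence $f$ is upper semicontinuous, and $\{f=0\}=\bigcap_n\{f<1/n\}$ is a $G_\delta$ set.

For integers $i,j\ge0$, the set $K+\lambda K'$ is a finite union of translates of $\beta^{-i}K+\lambda\gamma^{-j}K'$. In particular,
\begin{equation}\label{eq:renorm}
f(\lambda)\ge\beta^{-i}f(\lambda\beta^i\gamma^{-j}).
\end{equation}
By incommensurability, the orbit $\{\lambda\beta^i\gamma^{-j}:i,j\ge0\}$ is dense in $I$ for every $\lambda\in I$.

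If $f$ has a zero in $I$, then \eqref{eq:renorm} shows that $f$ vanishes on its whole orbit. This gives the second alternative. Otherwise the relatively closed sets $\{\lambda\in I:f(\lambda)\ge1/n\}$ cover $I$. By Baire's theorem, one of them contains an open interval $J$. Given $\lambda\in I$, choose $i,j$ with $\lambda\beta^i\gamma^{-j}\in J$. Then \eqref{eq:renorm} gives $f\ge\beta^{-i}/n$ on a neighborhood of $\lambda$, and compactness gives the first alternative.

Finally, suppose $W(K)+W(K')<1$. Choose $\xi_1>0$ and $\xi_2\in I$ such that $\Phi(K,\xi_1)$ and $\Phi(K',\xi_2)$ lie in arcs of total length less than one. Their sum is not all of $\T$. Theorem \ref{thm:lock}, with $L=(1,1)$, gives $t_1>0$ and $t_2\in I$ with $f(t_2/t_1)=0$. \qed

\section{Proofs for the Two Indicators}\label{app:ind}

\subsection{Proof of Lemma \ref{lem:width}}
Let $e_n\in(-\frac12,\frac12]$ be congruent to $\xi\beta^n$ modulo one. We may assume that $\sum_n|e_n|<\infty$. For $x=\sum_{n\ge1}d_n\beta^{-n}\in K_r(\beta)$ and $m\ge0$,
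\begin{equation}\label{eq:phase}
\xi\beta^mx\equiv\sum_{n\ge1}d_ne_{m-n}\pmod1 .
\end{equation}
Indeed, the corresponding terms differ by integers, and they are equal for all large $n$. The right side of \eqref{eq:phase} lies in the interval with endpoints $r\sum_n\min(e_n,0)$ and $r\sum_n\max(e_n,0)$. This interval does not depend on $m$ or $x$, and its length is $r\sum_n|e_n|$. The first claim follows.

Now let $P(z)=\sum_{i=0}^sc_iz^i$, with $c_s=1$, be the minimal polynomial of a Pisot number $\beta$. On the unit circle write $1/P(z)=\sum_{n\in\Z}g_nz^{-n}$. Then
\[
g_n=\frac1{2\pi \mathrm{i}}\oint_{|z|=1}\frac{z^{n-1}}{P(z)}\,dz,\qquad \sum_{i=0}^sc_ig_{n+i}=\mathbf 1_{\{n=0\}} .
\]
For $n\le s-1$ the integrand is $O(|z|^{-2})$ at infinity, and its only pole outside the unit circle is $\beta$. Thus $g_n=\xi\beta^n$ for $n\le s-1$, where $\xi=-1/(\beta P'(\beta))\neq0$.

The sequence $a_n=g_n-\xi\beta^n$ therefore vanishes for $n\le s-1$. Since $P(\beta)=0$, it satisfies $\sum_ic_ia_{n+i}=\mathbf 1_{\{n=0\}}$. As $P$ is monic with integer coefficients, induction shows that every $a_n$ is an integer. Hence $\|\xi\beta^n\|\le|g_n|$ for all $n$, and the first claim gives the second. \qed

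\subsection{Verification of Examples I--III}
\textbf{Example I.} Take $\xi=1$. Then $\sum_{n\in\Z}\|m^n\|=\sum_{n\ge1}m^{-n}=1/(m-1)$.

\medskip\noindent\textbf{Example II.} Let $\beta'$ be the conjugate of $\beta$, so that $|\beta'|=1/\beta$ and $\beta-\beta'=\sqrt\Delta$. Take $\xi=1/\sqrt\Delta$. For $n\ge0$ the number $\xi(\beta^n-\beta'^n)$ is an integer, because this sequence begins with $0,1$ and satisfies a monic integer recurrence of order two. Thus $\|\xi\beta^n\|\le\xi\beta^{-|n|}$ for all $n\in\Z$. Summing over $n$ gives the stated bound.

\medskip\noindent\textbf{Example III.} Let $P(z)=z^{n+1}-5z^n-1$. By Rouch\'e's theorem, $P$ has exactly $n$ roots in the open unit disc. Since $P(5)<0<P(5.2)$, the remaining root $\gamma_n$ lies in $(5,5.2)$. A nonconstant monic integer factor of $P$ not vanishing at $\gamma_n$ would have a nonzero constant term of modulus less than one. So $P$ is irreducible. Finally,
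\[
\frac1{P(z)}=-\frac1{5z^n}\sum_{l\ge0}\Big(\frac{z-z^{-n}}5\Big)^l\qquad(|z|=1),
\]
whence $\|1/P\|_A\le\frac15\sum_{l\ge0}(2/5)^l=\frac13$. \qed

\subsection{Proof of Lemma \ref{lem:thick}}
Each $K_r(\beta)$ is a translate of its negative, so we may assume that all $t_i>0$. The sum is then the set of subsums of the series that contains $r_i$ copies of $t_i\beta_i^{-n}$ for every $i$ and every $n\ge1$.

Let $0<x\le\min_it_i$. For each $i$, the largest of the numbers $t_i\beta_i^{-n}$, $n\ge1$, that is strictly smaller than $x$ is at least $x/\beta_i$. Hence the terms of the series that are strictly smaller than $x$ add up to at least
\[
\sum_ir_i\cdot\frac x{\beta_i}\cdot\frac{\beta_i}{\beta_i-1}=x\sum_i\frac{r_i}{\beta_i-1}\ge x .
\]
List the terms not exceeding $\min_it_i$ as $x_1\ge x_2\ge\cdots$, and put $s_l=\sum_{l'\ge l}x_{l'}$. We have shown that $x_l\le s_{l+1}$. Consequently
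\[
[0,s_l]=[0,s_{l+1}]\cup\big(x_l+[0,s_{l+1}]\big).
\]
Iterating this identity and using $s_l\to0$, we find that every point of $[0,s_1]$ is a subsum. \qed

\section{Proofs of the Remaining Results}\label{app:cons}

\subsection{Proof of Corollary \ref{cor:NPS}}
The identity $C_{1/\beta}=(\beta-1)K_1(\beta)$ only rescales $\lambda$. So it suffices to check the hypotheses of Theorem \ref{thm:zeroone} for $K_1(1/a)$ and $K_1(1/b)$.

In case (i) the two integers are distinct and at least three. By Example I, the width sum is at most $\frac12+\frac13<1$.

In case (ii), Example II with $\Delta=13$ gives $W(K_1(1/a))<0.52$, and Example III gives $W(K_1(\gamma_n))\le1/3$. To check incommensurability, note that $\Q(\theta^l)=\Q(\theta)$ for every Pisot number $\theta$ and every $l\ge1$. Indeed, only one embedding of $\Q(\theta)$ sends $\theta^l$ outside the unit disc, so only one fixes $\theta^l$. Commensurable Pisot numbers therefore generate the same field. But $\Q(\gamma_n)$ has degree $n+1$, and $\Q(\gamma_1)=\Q(\sqrt{29})\ne\Q(\sqrt{13})$. The same argument applies to the rows of Table \ref{tab} that contain an irrational number.

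The dimension sums of the three integer pairs appear in Table \ref{tab}. In case (ii) the dimension sum is greater than
\[
\frac{\log2}{\log((3+\sqrt{13})/2)}+\frac{\log2}{\log5.2}>0.5801+0.4204>1 .
\]

For the last claim, write $C_{1/3}+\lambda C_{1/4}=2\big(K_1(3)+\frac32\lambda K_1(4)\big)$. Take $\xi_1=\xi_2=1$, so that the two phase sets lie in $[0,\frac12]$ and $[0,\frac13]$. Along infinitely many solutions of \eqref{eq:pillai} we have $j\to\infty$. With $\omega=3^{j-1}$, each solution with $j\ge1$ gives $|\omega\cdot\frac32\lambda-4^l|\le R/2$. Hence $(1,\frac32\lambda)$ is locked, and Theorem \ref{thm:lock}(ii) applies. \qed

\subsection{Proofs of Theorem \ref{thm:sharp} and Corollary \ref{cor:stable}}
In Theorem \ref{thm:sharp}, the first statement implies the second by Lemma \ref{lem:thick}, and the second clearly implies the third. If the first fails, Example I gives $\sum_iW(K_{r_i}(m_i))<1$. Theorem \ref{thm:lock}, with $L=(1,\dots,1)$, then provides a null sum, so the third fails. \qed

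\medskip
For Corollary \ref{cor:stable}, the inequality $\tau\tau'<1$ is equivalent to $\frac\tau{1+\tau}+\frac{\tau'}{1+\tau'}<1$. Choose $w>\frac\tau{1+\tau}$ and $w'>\frac{\tau'}{1+\tau'}$ with $w+w'<1$. For a large integer $m$, let
\[
K=K_{\lfloor w(m-1)\rfloor}(m),\qquad K'=K_{\lfloor w'm\rfloor}(m+1).
\]
The bases are coprime and the widths are at most $w$ and $w'$. As $m\to\infty$, the normalized thicknesses tend to $w$ and $w'$, and both dimensions tend to one. So the thickness and dimension requirements hold for large $m$.

The set of $(\lambda,u)$ in the statement is closed, and its section at $\lambda$ is $K-\lambda K'$. By Theorem \ref{thm:zeroone}, this section is null for a dense set of $\lambda$. Hence the set contains no open rectangle and is nowhere dense. For the pairs in Corollary \ref{cor:NPS} the argument is identical. \qed

\subsection{Proof of Theorem \ref{thm:all}}
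Let $\beta=1/a$ and $\gamma=1/b$. For a Pisot number $\theta$, the quantity $\|\theta^n\|$ decays exponentially as $n\to\pm\infty$. For $n\to+\infty$ this holds because the trace of $\theta^n$ is an integer. We can therefore choose $M\ge1$ with $\sum_{|n|\ge M}\|\theta^n\|<\frac12$ for both $\theta=\beta$ and $\theta=\gamma$.

For $N>2M$, let $E_\theta\subset K_1(\theta)$ consist of the sums $\sum_{n\ge1}d_n\theta^{-n}$, with $d_n\in\{0,1\}$, in which $d_n=0$ whenever $n$ is at distance less than $M$ from a multiple of $N$. Then $E_\theta=K(\theta^N,D)$ for a digit set $D$ with $2^{N-2M+1}$ elements. Since $\theta>2$, its first-level pieces are disjoint, and
\[
\dim E_\theta=\frac{N-2M+1}N\cdot\frac{\log2}{\log\theta}.
\]
Apply \eqref{eq:phase} with base $\theta$, with $\xi=1$, and with $m$ a multiple of $N$. Only terms with $|m-n|\ge M$ can be nonzero. Thus $W(E_\theta)<\frac12$ with respect to the base $\theta^N$.

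The bases $\beta^N$ and $\gamma^N$ are incommensurable, so Theorem \ref{thm:zeroone} applies to $E_\beta$ and $E_\gamma$. It remains to take $N$ large and to set $E=(\beta-1)E_\beta$ and $F=(\gamma-1)E_\gamma$. \qed

\subsection{Proof of Corollary \ref{cor:triple}}
Take $\xi_1=\xi_2=\xi_3=1$. Each of the three sets lies in $[0,\frac12]$ and is invariant under multiplication by its base modulo one. Hence all three phase sets lie in $[0,\frac12]$.

Let $L(x_1,x_2,x_3)=(x_3-x_1,\,x_3-x_2)$. If $L(x)\equiv(\frac13,\frac23)$ modulo $\Z^2$, then $x_1,x_2,x_3$ are equally spaced on $\T$, and no arc of length $\frac12$ contains all three. So Assumption \ref{ass:gap} holds. By Theorem \ref{thm:lock}, there are $t_1,t_2,t_3>0$ for which the compact set
\[
L\big(t_1K_1(3)\times t_2K_2(5)\times t_3K_3(7)\big)
\]
has zero area. This is exactly the set of $(u_1,u_2)$ for which the triple intersection is nonempty. \qed

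\end{document}
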